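\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[square,authoryear]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\dd}{{\rm d}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Finite electromagnetic solids with closed timelike curves\\
\medskip
\Large Negative mass and traversable wormholes under the dominant energy condition}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct smooth, stationary, geodesically complete solutions of the four-dimensional Einstein equations which contain closed timelike curves and whose source is a body of finite size obeying the dominant and strong energy conditions. The body is a charged elastic solid with a fixed causal constitutive law and an arbitrarily weak permanent magnetization. Space can be any closed connected orientable three-manifold with finitely many punctures. Outside the body, each end is exactly Schwarzschild, with a prescribed mass of either sign. This answers the question whether a finite nonsingular body satisfying the energy conditions can violate chronology. It also gives bodies of negative mass, bodies with an exactly flat exterior, and horizonless traversable wormholes, all without exotic matter. The proof uses the covariant material description of electromagnetic continua, with the reference tensors of the solid treated as unknowns. We also show that, in this class of spacetimes, nonpositive mass or nontrivial topology forces closed timelike curves.
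\end{abstract}

\tableofcontents

\section{Introduction}

Rotating matter can produce closed timelike curves. The classical examples are the dust cylinder of \cite{vS1937}, the universe of \cite{Go1949}, and the charged dust of \cite{SoRa1968}. They satisfy the energy conditions, but their sources are infinite. \cite{Ti1974} suggested that a finite cylinder could have the same effect. The question for bodies of finite size was recorded as open by \cite{Th1993}, and is discussed further in \cite{Bo2003}. The theorems of \cite{Ti1977} and \cite{Ha1992} obstruct the \emph{creation} of closed timelike curves from regular initial data, but do not apply to a body in equilibrium.

Two related questions concern the other standard consequences of the energy conditions. Positivity of mass (\cite{ScYa1981}, \cite{Wi1981}) is proved on a spacelike hypersurface. Topological censorship (\cite{FrScWi1993}), which forbids the traversable wormholes of \cite{MoTh1988}, is proved under global hyperbolicity. One may ask whether these causal assumptions are needed when spacetime is complete, is vacuum outside a bounded body, and solves the field equations of a causal matter model.

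This paper settles the three questions by one construction. Its starting point is the variational theory of electromagnetic continua of \cite{GB2024,GB2025}, from which we take two ideas.
\begin{itemize}
\item[(i)] \textbf{Reference tensors.} A body is described by a constitutive law and by tensors fixed on a material manifold. We keep the law fixed and solve for these tensors. The total stress-energy-momentum tensor then depends algebraically on the unknowns. Its Poynting term allows a solid at rest to carry the momentum density that vorticity requires.
\item[(ii)] \textbf{Covariance.} A variation of the world-tube can be converted into a variation of the spacetime fields. The equation of motion of the solid therefore never has to be solved.
\end{itemize}
The Einstein--Maxwell--elastic system is reduced in this way to one identity between two-forms and one pointwise inequality on a three-manifold.

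\paragraph{Results of the paper.} The main result is Theorem \ref{main}. It produces smooth, geodesically complete solutions with an everywhere timelike Killing field, a compact body, and the dominant and strong energy conditions. Its consequences are as follows.
\begin{itemize}
\item[(i)] \textsf{Finite bodies with closed timelike curves.} There are such solutions on $\R^4$, with a Schwarzschild exterior of any positive mass, in which every event lies on a closed timelike curve.
\item[(ii)] \textsf{Negative and zero mass.} The exterior can instead be Schwarzschild with any negative mass, or exactly Minkowski.
\item[(iii)] \textsf{Wormholes.} There can be any finite number of ends, with independent masses, joined by a body of arbitrary orientable topology. All ends communicate in both directions, and there is no horizon.
\item[(iv)] \textsf{Necessity of chronology violation.} In this class of spacetimes, the absence of closed timelike curves implies that space is $\R^3$ and that the mass is positive (Proposition \ref{sharp}).
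\end{itemize}
The solutions are eternal and strongly stressed. We make no claim about their stability or their formation, and we do not treat the dust cylinder considered by Tipler.

\paragraph{Comparison with the literature.} The closest earlier work is \cite{Na2007}. It shows that stretching a Lorentzian metric transversally to a nowhere integrable spacelike distribution enforces the dominant energy condition, and deduces that this condition hardly restricts topology. The dominance of vorticity in \S\ref{core_metric} is a stationary form of that mechanism. Nardmann's theorem concerns the curvature inequality. The points added here are the vacuum ends of prescribed mass, geodesic completeness, and the solution of the field equations of a fixed Lagrangian matter model.

Earlier solutions with related properties each lack one of the features above. The asymptotically flat dust cloud of \cite{Bo1977} is singular. The time machine of \cite{Or2007} is not known to be complete. The wormhole of \cite{ScAi1996} satisfies the energy conditions and has closed timelike curves, but it passes through a Reissner--Nordstr\"om interior, with its horizons and singularities. The wormholes of \cite{ClGaGu2016} carry NUT charge. The over-rotating solutions of \cite{GiHe1999} are five-dimensional. To our knowledge, no complete four-dimensional example with a compact source was known for any of (i)--(iii). Some source is needed, since a complete vacuum spacetime with a timelike Killing field is flat, \cite{Ch2019}.

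Prescribing a metric and reading off its source is an old method, see \cite{He1967} and \cite{HPHe2017}. In general it gives a tensor and no matter equations. Proposition \ref{reduction} supplies these equations for our class of metrics.

\paragraph{Plan of the paper.} In \S\ref{setting} we describe the matter model and prove that it is causal. In \S\ref{stationary} we reduce the stationary equations to the material manifold. In \S\ref{construction} we state the main theorem and construct the body. The global properties are proved in \S\ref{global}, and \S\ref{conclusion} concludes.

\section{Variational setting for charged and magnetized solids}\label{setting}

We use the signature $(-,+,+,+)$ and units in which the speed of light is $1$ and the Einstein equations read $Ein=T$. The volume form and Hodge star of the spacetime $(\mathcal M,\mathsf g)$ are $\mu(\mathsf g)$ and $\star$, and $\sigma\wedge\star\sigma=|\sigma|^2\mu(\mathsf g)$ for a differential form $\sigma$.

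\subsection{Geometric setting}

\paragraph{World-tube and reference tensors.} Let $\mathcal B$ be a compact oriented three-manifold with boundary. A world-tube is an embedding $\Phi:\R\times\mathcal B\to\mathcal M$ with timelike world-lines. We write $u$ for their future unit tangent and $X=\pi_{\mathcal B}\circ\Phi^{-1}$ for the map assigning to an event its material point. The body carries four smooth reference tensors on $\mathcal B$:
\begin{itemize}
\item[-] a Riemannian metric $G_0$, which defines the relaxed state and need not be flat;
\item[-] a mass three-form $R_0$, positive in the interior of $\mathcal B$;
\item[-] a charge three-form $Q_0$;
\item[-] a remanence two-form $\beta_0$, which describes the permanent magnetization.
\end{itemize}
The last two have compact support in the interior of $\mathcal B$.

\paragraph{Spacetime fields.} The mass density $\rho$ is defined by $X^*R_0=\rho\,\mathbf i_u\mu(\mathsf g)$. The deformation tensor $\mathsf c$ is the positive endomorphism of $u^\perp$ obtained from $X^*G_0$ by raising an index. We put $\beta=X^*\beta_0$. Since $\mathbf i_u\beta=0$, this form is dual in $u^\perp$ to a vector $B_r$, the remanent induction. The fields $\rho$, $\beta$, $X^*Q_0$ are extended by zero outside the body. Finally, $A$ is the electromagnetic potential, $F=\dd A$, and
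\[
\mathcal H=F-\beta .
\]

\subsection{Lagrangian density and field equations}

We fix the Lagrangian density
\begin{equation}\label{ell}
\ell=-\epsilon\,\mu(\mathsf g)-\frac12\,\mathcal H\wedge\star\mathcal H+A\wedge X^*Q_0,
\qquad
\epsilon=\rho\,\det\Big(\frac{\mathsf c^{1/2}+\mathsf c^{-1/2}}{2}\Big),
\end{equation}
and let $\mathscr S(\mathsf g,A,\Phi)$ be the integral of $\frac12R(\mathsf g)\mu(\mathsf g)+\ell$. This is an electromagnetic solid in the sense of \cite{GB2025}, with $Q_0$ and $\beta_0$ among its material tensors. In the rest frame, the electromagnetic term is $\frac12|E|^2-\frac12|B-B_r|^2$. This is the usual law of an ideal hard magnet, with $H=B-B_r$, see \cite{Zh2019}. The elastic law is isotropic and is relaxed at $\mathsf c=1$. It is the rigid solid of \cite{Be1985}, see \cite{Nat2019}.

\begin{lemma}[Field equations]\label{equations}
The equations obtained by varying $\mathsf g$ and $A$ are
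\begin{equation}\label{EM}
Ein(\mathsf g)=T_{\rm el}+T_{\rm em},\qquad \dd\star\mathcal H=X^*Q_0,
\end{equation}
where $(T_{\rm em})_{\mu\nu}=\mathcal H_{\mu\lambda}\mathcal H_\nu{}^\lambda-\frac12|\mathcal H|^2\mathsf g_{\mu\nu}$ and
\begin{equation}\label{Tel}
T_{\rm el}=\epsilon\,u^\flat\otimes u^\flat+S,\qquad S=\epsilon\,(\mathsf c-1)(\mathsf c+1)^{-1}\ \text{ on }u^\perp .
\end{equation}
A smooth solution of \eqref{EM} is also critical with respect to $\Phi$.
\end{lemma}

\begin{proof}
Write $R_0=8\,\mathsf m\,\mu(G_0)$, with $\mathsf m$ a function on $\mathcal B$. Then $\rho=8\,\mathsf m\sqrt{\det\mathsf c}$, and hence
\begin{equation}\label{det}
\epsilon=\mathsf m(X)\det\big(1+\mathsf g^{-1}X^*G_0\big).
\end{equation}
Differentiating \eqref{det} gives \eqref{Tel} for the tensor $2\,\partial\epsilon/\partial\mathsf g^{\mu\nu}-\epsilon\,\mathsf g_{\mu\nu}$. The forms $\mathcal H$ and $A\wedge X^*Q_0$ do not involve the metric, so the remaining variations are those of Maxwell theory.

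The last claim is the variation conversion of \cite{GB2025}. A compactly supported variation of $\Phi$ is generated by a flow $\psi_\tau$ on $\mathcal M$. By covariance, $\mathscr S$ changes in the same way along $(\mathsf g,A,\psi_\tau\circ\Phi)$ as along $(\psi_\tau^*\mathsf g,\psi_\tau^*A,\Phi)$. The derivative along the second family vanishes by \eqref{EM}.
\end{proof}

\subsection{Energy conditions and characteristic speeds}

By \eqref{Tel}, the principal stresses lie strictly between $-\epsilon$ and $\epsilon$ wherever $\rho>0$. Thus both parts of the source satisfy the dominant energy condition in every state. The model is also causal. The next proof uses the expansion of the Lagrangian in squares of forms, as in \cite{Wo2011}.

\begin{proposition}[Causality of the matter model]\label{causal}
On a given spacetime, and wherever $\rho>0$, the characteristics of the matter equations consist of the light cone and of the acoustic cones of the solid. In the rest frame, all acoustic speeds are real and lie in $(0,1]$.
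\end{proposition}

\begin{proof}
The field $\mathcal H$ satisfies $\dd\mathcal H=-X^*\dd\beta_0$ and $\dd\star\mathcal H=X^*Q_0$. These sources are functions of $(X,\dd X)$. The equation of the solid is $\operatorname{div}T_{\rm el}=-\operatorname{div}T_{\rm em}$, whose right side is therefore a function of $(X,\dd X,\mathcal H)$. So the two systems are coupled only through terms of lower order.

Let $e^1,e^2,e^3$ be a $G_0$-orthonormal coframe. By the Cauchy--Binet formula, the determinant in \eqref{det} equals $\sum_I|X^*e^I|^2$, summed over increasing multi-indices $I$. Under a rank-one change $\dd X\to\dd X+\tau\,\zeta\otimes k$, the form $X^*e^I$ changes by $\tau\,k\wedge\sigma_I$, where $\sigma_I=X^*(\mathbf i_\zeta e^I)$ is spatial. For $k=v\,u^\flat+n$, with $n$ a spatial unit covector, the principal symbol is thus proportional to the quadratic form
\[
\zeta\longmapsto\sum_I|k\wedge\sigma_I|^2=-v^2\sum_I|\sigma_I|^2+\sum_I|n\wedge\sigma_I|^2 .
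\]
The indices of length one contribute $|\zeta|^2_{G_0}$ to each sum, and $|n\wedge\sigma_I|\le|\sigma_I|$. Hence the symbol degenerates only for $0<v^2\le1$.
\end{proof}

\section{Stationary solids and reduction to the material manifold}\label{stationary}

\paragraph{Stationary metrics.} Let $\Sigma$ be an oriented three-manifold with a Riemannian metric $h$, a positive function $N$, and a one-form $\alpha$. On $\mathcal M=\R\times\Sigma$ consider
\begin{equation}\label{metric}
\mathsf g=-N^2(\dd t+\alpha)^2+h,\qquad u=N^{-1}\partial_t .
\end{equation}
We identify $u^\perp$ with $T\Sigma$, and use $*$ and $|\cdot|$ for the Hodge star and norm of $h$. The twist and vorticity one-forms are
\[
\theta=N^3*\dd\alpha,\qquad\omega=\frac{\theta}{2N^2}.
\]
The Ricci tensor of \eqref{metric} is classical (\cite[\S95]{LaLi1975}, \cite{Ge1971}):
\[
Ric(u,u)=\frac{\Delta N}N+2|\omega|^2,\qquad Ric(u,\cdot)|_{u^\perp}=-\frac{*\dd\theta}{2N^2},
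\]
\[
Ric|_{u^\perp}=Ric(h)-\frac{\nabla^2N}{N}+2\big(|\omega|^2h-\omega\otimes\omega\big).
\]
Let $(\epsilon_0,S_0)$ be the energy density and stress given by the Einstein tensor of the static metric $-N^2\dd t^2+h$. The scalar curvature of $\mathsf g$ exceeds that of the static metric by $2|\omega|^2$. Therefore
\begin{equation}\label{Ein}
Ein(u,u)=\epsilon_0+3|\omega|^2,\qquad Ein|_{u^\perp}=S_0+|\omega|^2h-2\,\omega\otimes\omega .
\end{equation}

\paragraph{Electromagnetic potentials.} Given functions $U,V$ on $\Sigma$, put $E=\dd U/N$ and $H=\dd V/N$. Subtracting the Maxwell energy and stress of $(E,H)$ from \eqref{Ein} leaves
\begin{equation}\label{matter}
\begin{aligned}
\epsilon&=\epsilon_0+3|\omega|^2-\tfrac12\big(|E|^2+|H|^2\big),\\
S&=S_0+|\omega|^2h-2\,\omega\otimes\omega-\tfrac12\big(|E|^2+|H|^2\big)h+E\otimes E+H\otimes H .
\end{aligned}
\end{equation}
We shall keep this pair in the open convex cone
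\[
\mathcal C=\big\{(\epsilon,S)\;:\;\|S\|<\tfrac12\epsilon,\ \ \epsilon+\operatorname{tr}S>0\big\},
\]
where $\|\cdot\|$ is the operator norm. For $(\epsilon,S)\in\mathcal C$, the tensor $\epsilon\,u^\flat\otimes u^\flat+S$ satisfies the dominant and strong energy conditions.

\begin{proposition}[Reduction to the material manifold]\label{reduction}
Let $N,h,\alpha,U,V$ be smooth and let $\mathcal B\subset\Sigma$ be a compact domain with smooth boundary. Assume that:
\begin{itemize}
\item[\bf(a)] $\alpha$, $\dd U$, $\dd V$ have compact support in the interior of $\mathcal B$;
\item[\bf(b)] $\dd\theta=2\,\dd U\wedge\dd V$;
\item[\bf(c)] the pair \eqref{matter} lies in $\mathcal C$ in the interior of $\mathcal B$ and vanishes outside $\mathcal B$, and $S/\epsilon$ extends smoothly to $\partial\mathcal B$.
\end{itemize}
Then there are reference tensors on $\mathcal B$ for which the metric \eqref{metric}, the potential $A=U(\dd t+\alpha)$, and the inclusion $\Phi:\R\times\mathcal B\to\mathcal M$ solve \eqref{EM}. The energy density and stress of the solid are given by \eqref{matter}. Moreover $\rho\ge\epsilon/2$, $F=0$ outside the body, and
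\begin{equation}\label{Br}
B_r=U*\dd\alpha-H .
\end{equation}
\end{proposition}

\begin{proof}
Put $\mathsf c=(1+S/\epsilon)(1-S/\epsilon)^{-1}$ and $\rho=\epsilon\det(1-S^2/\epsilon^2)^{1/2}$, and define
\[
G_0=h(\mathsf c\,\cdot,\cdot),\qquad R_0=\rho\,\mu(h),\qquad
\beta_0=U\dd\alpha-*H,\qquad Q_0=\dd(*E)+\dd V\wedge\dd\alpha .
\]
By {\bf(a)} and {\bf(c)}, these are admissible reference tensors. Substitution in \eqref{ell} and \eqref{Tel} returns the pair $(\epsilon,S)$, and $\rho\ge(3/4)^{3/2}\epsilon\ge\epsilon/2$.

Let $e^0=N(\dd t+\alpha)$. Then $F=E\wedge e^0+U\dd\alpha$, so that
\[
\mathcal H=E\wedge e^0+*H,\qquad\star\mathcal H=*E-\dd V\wedge(\dd t+\alpha).
\]
Hence $\dd\star\mathcal H=X^*Q_0$. The components of the Einstein equations along $(u,u)$ and on $u^\perp\times u^\perp$ hold by \eqref{Ein} and \eqref{matter}. The solid has no mixed components, while
\[
T_{\rm em}(u,\cdot)|_{u^\perp}=-*(E\wedge H)=-\frac{*(\dd U\wedge\dd V)}{N^2}.
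\]
By {\bf(b)}, this equals $Ein(u,\cdot)|_{u^\perp}$.
\end{proof}

\section{Construction of the body}\label{construction}

\begin{theorem}[Finite solids with prescribed topology and masses]\label{main}
Let $\Sigma$ be the complement of $k\ge1$ points in a closed connected orientable three-manifold $\overline\Sigma$. Let $M_1,\dots,M_k$ be real numbers and let $\eta>0$. There exist a compact body $\mathcal B\subset\Sigma$, reference tensors on $\mathcal B$, and a $C^\infty$ stationary solution of \eqref{EM} on $\R\times\Sigma$, with world-tube $\R\times\mathcal B$, such that:
\begin{itemize}
\item[\bf(i)] The complement of the world-tube has $k$ components. On the $i$th one, $F=0$ and $\mathsf g$ is isometric to an exterior region $\{r>{\rm const}\}$ of the Schwarzschild spacetime of mass $M_i$.
\item[\bf(ii)] In the interior of the body, $\rho>0$, $(\epsilon,S)\in\mathcal C$, and $|B_r|^2\le\eta\rho$. In particular, the dominant and strong energy conditions hold everywhere.
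\item[\bf(iii)] The Killing field $\partial_t$ is everywhere timelike, and $\mathsf g$ is geodesically complete.
\item[\bf(iv)] Any event can be joined to any event by a future-directed timelike curve, and every event lies on a closed timelike curve.
\end{itemize}
\end{theorem}

In this section we verify the hypotheses of Proposition \ref{reduction} and prove {\bf(i)} and {\bf(ii)}. Three parameters are chosen in turn: a small anisotropy $\Lambda_0$, a large vorticity $s$, and a large radius $R$.

\subsection{The ends and the vorticity form}\label{ends}

\paragraph{Spherical metrics.} For a mass function $m(r)$, on a range where $r>\max(0,2m)$, consider
\begin{equation}\label{spherical}
h=f^{-2}\dd r^2+r^2(\dd\vartheta^2+\sin^2\vartheta\,\dd\varphi^2),\qquad f=\sqrt{1-\frac{2m}r},\qquad\frac{N'}N=\frac m{r(r-2m)}.
\end{equation}
These are the static metrics without radial pressure of \cite{Ei1939}. If $\Pi$ is the projection onto the spheres, then
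\begin{equation}\label{cluster}
\epsilon_0=\frac{2m'}{r^2},\qquad S_0=\epsilon_0\,\frac{m}{2(r-2m)}\,\Pi .
\end{equation}
For $\alpha=a(r)\sin^2\vartheta\,\dd\varphi$, with $(r,\vartheta,\varphi)$ positively oriented, one finds
\begin{equation}\label{twist}
\theta=N^3\Big(\frac{2a}{fr^2}\cos\vartheta\,\dd r+fa'\,\dd\cos\vartheta\Big),\qquad
\dd\theta=(La)\,\dd r\wedge\dd\cos\vartheta,
\end{equation}
where $La=(N^3fa')'-2N^3a/(fr^2)$. In particular, if $m$ is constant, $N=f$, and $a=1/(r-2m)$, then
\begin{equation}\label{dipole}
\theta=\dd b_0,\qquad b_0=-\frac{\cos\vartheta}{r^2}.
\end{equation}
This dipole field has no zeros.

\paragraph{A nowhere vanishing exact two-form.} Put $m_i=M_i-1$. The missing unit of mass will be added in \S\ref{outer}.

\begin{lemma}\label{contact}
There are an orientation of $\Sigma$, a one-form $\alpha_1$ on $\Sigma$, and positively oriented coordinates $(r,\vartheta,\varphi)$ on each end, such that $\dd\alpha_1$ vanishes nowhere and, for large $r$ on the $i$th end,
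\[
\alpha_1=\frac{\sin^2\vartheta}{r-2m_i}\,\dd\varphi .
\]
\end{lemma}

\begin{proof}
Every closed orientable three-manifold has a one-form $\lambda$ with $\lambda\wedge\dd\lambda$ nowhere zero, \cite{Ma1971}. By Darboux's theorem, there are coordinates centered at each puncture in which
\[
\lambda=\dd x^3+x^1\dd x^2-x^2\dd x^1=\dd x^3+|x|^2\sin^2\vartheta\,\dd\varphi .
\]
Obtain $\alpha_1$ from $\lambda$ by subtracting the differential of a function equal to $x^3$ near each puncture. Set $r=2m_i+|x|^{-2}$, and orient $\Sigma$ by $-\lambda\wedge\dd\lambda$.
\end{proof}

Fix a positive volume form $\mu_0$ on $\Sigma$ and define the nowhere vanishing vector field $Y$ by $\mathbf i_Y\mu_0=\dd\alpha_1$. Let $b_0$ be a smooth function on $\Sigma$ given by \eqref{dipole} far out on each end. There we have $\dd b_0\wedge\dd\alpha_1=N^3|\dd\alpha_1|^2\mu(h)$ for the Schwarzschild metric of mass $m_i$. Hence $Yb_0>0$ outside a compact set.

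\subsection{The electromagnetic potentials in the core}\label{core_potentials}

We need a twist form which is positive on $Y$ and satisfies {\bf(b)}. It cannot be taken exact in general, because the flow of $Y$ may be recurrent. The following lemma confines the decrease of a potential to finitely many thin layers, where the electromagnetic field will compensate for it. It is an elementary case of convex integration (\cite{Gr1986}), proved with disjoint transversals in the manner of \cite{Wil1966}.

\begin{lemma}\label{layers}
There are smooth functions $b$ and $V_1$ on $\Sigma$ such that $b-b_0$ and $V_1$ have compact support and
\begin{equation}\label{sector}
\sqrt3\;Yb+|YV_1|>0\quad\text{on }\Sigma .
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth compactly supported $\delta\ge0$ with $Yb_0+\delta>0$. By a partition of unity, $\delta$ is a finite sum of smooth functions $\delta_l\ge0$, each with compact support in the part $D\times(0,T_l)$ of a flow box $D\times(0,2T_l)$. Here $D$ is an open disc, the coordinates are $(y,\tau)$, and $Y=\partial_\tau$.

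After refining this sum, we can assume that there are pairwise disjoint closed discs $\overline D_l\times\{\tau_l\}$, with $\overline D_l\subset D$ and $T_l<\tau_l<2T_l$, such that $\supp\delta_l\subset D_l\times(0,T_l)$. To see this, treat the boxes one at a time. The finitely many discs already chosen are compact and transverse to $Y$, so they meet each compact orbit segment in a finite set. Every $y$ in the projection of $\supp\delta_l$ is therefore the center of a small closed disc which, at a suitable height in $(T_l,2T_l)$, misses them. Finitely many of the corresponding open discs cover this projection. Perturb their heights to be distinct, and split $\delta_l$ by a subordinate partition of unity in $y$.

Thicken the discs to pairwise disjoint compact sets $\mathcal O_l=\overline D_l\times J_l$, where $J_l\subset(T_l,2T_l)$ is an interval around $\tau_l$. Let $\chi_l(\tau)$ be a bump function of integral one supported in $J_l$, and set
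\[
b_l(y,\tau)=\int_0^\tau\big(\delta_l(y,\tau')-I_l(y)\chi_l(\tau')\big)\,\dd\tau',\qquad I_l(y)=\int_0^{T_l}\delta_l(y,\tau')\,\dd\tau' .
\]
The function $b_l$ has compact support in its box, and $Yb_l=\delta_l$ outside $\mathcal O_l$. Thus $b=b_0+\sum_lb_l$ satisfies $Yb=Yb_0+\delta>0$ outside $\bigcup_l\mathcal O_l$. Since the $\mathcal O_l$ are disjoint, there is a compactly supported $V_1$ equal to $C\tau$ near each of them. Then \eqref{sector} holds for large $C$.
\end{proof}

By \eqref{sector}, the function
\[
e=\tfrac12\Big(Yb+\sqrt{(Yb)^2+8(YV_1)^2}\Big)
\]
is smooth and positive. Put $U_1=YV_1/e$, which is supported in $\supp V_1$. Since $e^2-e\,Yb-2(YV_1)^2=0$, we have
\[
YV_1=e\,U_1,\qquad Yb=e\,(1-2U_1^2).
\]
Inequality \eqref{sector} now reads $\sqrt3(1-2U_1^2)+|U_1|>0$, that is,
\begin{equation}\label{Ubound}
2U_1^2<\tfrac32 .
\end{equation}
Define the one-forms $\theta_1=\dd b+2U_1\dd V_1$ and $\xi=\dd V_1-U_1\theta_1$. They satisfy
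\begin{equation}\label{theta1}
\dd\theta_1=2\,\dd U_1\wedge\dd V_1,\qquad\theta_1(Y)=e>0,\qquad\xi(Y)=0 .
\end{equation}

\subsection{The metric in the core}\label{core_metric}

Choose $r_1$ so large that the regions $\{r\ge r_1\}$ miss $\supp V_1$, that $r_1>2\max_i|m_i|$, and that $\alpha_1$ and $\theta_1$ have their dipole forms on these regions. The \emph{core} is the compact set $K=\Sigma\setminus\{r>r_1\}$.

\paragraph{Metrics with prescribed twist.} Let $N$ and $\Lambda$ be positive functions. Let $\gamma$ be a fiber metric on $T\Sigma/\R Y$ whose area form is $\dd\alpha_1$. Locally, $\gamma=(e^1)^2+(e^2)^2$ with $e^1\wedge e^2=\dd\alpha_1$. Since $\theta_1(Y)>0$, the forms $\Lambda e^1$, $\Lambda e^2$, $\Lambda^2N^{-3}\theta_1$ are a positively oriented coframe. It is orthonormal for
\begin{equation}\label{h}
h=\Lambda^2\gamma+\Lambda^4N^{-6}\,\theta_1\otimes\theta_1,\qquad\text{and hence}\qquad N^3*\dd\alpha_1=\theta_1 .
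\end{equation}
Conversely, every metric satisfying the second relation has this form, with $\Lambda^{-2}=N^{-3}|\theta_1|$. By \eqref{dipole}, this applies on $\{r\ge r_1\}$ to the Schwarzschild data of mass $m_i$ with $N=f$.

Extend these $N$ and $\gamma$ smoothly to $\Sigma$, with $N=1$ on $\supp V_1$. The extension of $\gamma$ is obtained by a partition of unity followed by a normalization of the area. Next extend $\Lambda$ so that it equals a constant $\Lambda_0$ on $\supp V_1$. On that set, $|\theta_1|=\Lambda_0^{-2}$. Since $\xi(Y)=0$, we also have $|\xi|=\Lambda_0^{-1}|\xi|_\gamma$. Thus
\begin{equation}\label{xi}
|\xi|\le C\Lambda_0|\theta_1|,
\end{equation}
with $C$ independent of $\Lambda_0$. Outside $\supp V_1$ we have $\xi=0$.

\paragraph{Large vorticity.} For $s>0$, set
\begin{equation}\label{scaling}
\alpha=s\,\alpha_1,\qquad U=U_1,\qquad V=s\,V_1 .
\end{equation}
Then $\theta=s\theta_1$, and condition {\bf(b)} holds by \eqref{theta1}.

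\begin{lemma}\label{core}
If $\Lambda_0$ is small and then $s$ is large, we have $(\epsilon,S)\in\mathcal C$ and $|B_r|^2\le\eta\epsilon/2$ on $K$, where $B_r$ is given by \eqref{Br}.
\end{lemma}

\begin{proof}
The fields $U$, $V$, $\xi$ vanish wherever $N\ne1$. Hence
\[
H=2U\omega+s\xi,\qquad B_r=-s\xi,\qquad|s\xi|\le2C\Lambda_0|\omega| .
\]
The quantities $\epsilon_0$, $S_0$, $E$ do not depend on $s$. With $n=\omega/|\omega|$, formula \eqref{matter} therefore gives
\begin{equation}\label{leading}
\frac{(\epsilon,S)}{|\omega|^2}=\Big(3-2U^2,\ (1-2U^2)(h-2\,n\otimes n)\Big)+O(\Lambda_0)+O(s^{-2})
\end{equation}
uniformly on $K$. The constant in the first error is independent of $\Lambda_0$ and $s$. The constant in the second depends on $\Lambda_0$, and uses that $\theta_1$ has no zeros on the compact set $K$.

By \eqref{Ubound}, the leading pair in \eqref{leading} satisfies
\[
3-2U^2\ge\tfrac32,\qquad|1-2U^2|\le\tfrac13(3-2U^2),\qquad(3-2U^2)+(1-2U^2)\ge1 .
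\]
In orthonormal frames, it thus ranges over a fixed compact subset of $\mathcal C$. For small $\Lambda_0$ and then large $s$, we get $(\epsilon,S)\in\mathcal C$ and $\epsilon\ge|\omega|^2$. It follows that $|B_r|^2\le4C^2\Lambda_0^2\,\epsilon\le\eta\epsilon/2$.
\end{proof}

Since $\dd\alpha_1\ne0$, Stokes' theorem gives a small circle $c_0\subset K$ with $\int_{c_0}\alpha_1>0$. For a curve $c$ in $\Sigma$, let $\mathsf L(c)=\int|\dot c|/N$ be its optical length. We now fix $\Lambda_0$ and $s$ as in Lemma \ref{core}, with $s$ also so large that
\begin{equation}\label{loop}
\int_{c_0}\alpha>\mathsf L(c_0).
\end{equation}

\subsection{The outer layer and the junction with the vacuum}\label{outer}

On $\{r\ge r_1\}$ we have $\epsilon_0=0$, $S_0=0$, $E=H=0$, and $\omega\ne0$. Thus
\begin{equation}\label{vortical}
(\epsilon,S)=|\omega|^2\big(3,\ h-2\,n\otimes n\big)\in\mathcal C
\end{equation}
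at every radius. It remains to end the body. We do this on each end in the layer $R\le r\le4R$, with $R>r_1$ large, and leave all fields unchanged for $r\le R$. The constants below may depend on $s$ and $M_i$, but not on $R$.

\paragraph{The mass layer.} Let $\kappa$ be smooth, equal to $0$ on $(-\infty,1]$ and to $1$ on $[4,\infty)$, with $\kappa'>0$ on $(1,4)$. Define $h$ and $N$ by \eqref{spherical} with
\[
m(r)=m_i+\kappa(r/R),\qquad N=f\ \text{ for }r\le R .
\]
For $r\ge4R$ this is the Schwarzschild metric of mass $M_i$, with $N$ a constant multiple of $f$. By \eqref{cluster}, on $R<r<4R$ we have
\begin{equation}\label{shell}
\epsilon_0>0,\qquad\|S_0\|\le CR^{-1}\epsilon_0,
\end{equation}
and $\epsilon_0\ge R^{-3}/C$ on $\frac32R\le r\le\frac72R$.

\paragraph{Removal of the vorticity.} Continue $a=s/(r-2m_i)$ from $r\le R$ to $r\le4R$ as a solution of the linear equation $La=0$. In the variable $x=r/R\in[1,4]$, the functions $N$ and $f$ tend to $1$ with all derivatives as $R\to\infty$. By continuous dependence, $Ra\to s/x$ in $C^2$.

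Let $\chi$ be smooth, equal to $1$ for $x\le2$ and to $0$ for $x\ge3$. We take
\[
\alpha=\chi(r/R)\,a(r)\sin^2\vartheta\,\dd\varphi .
\]
By \eqref{twist}, $\dd\theta=j(r)\,\dd r\wedge\dd\cos\vartheta$, where $j=L(\chi a)$ is supported in $[2R,3R]$ and is $O(R^{-3})$. Let $\widetilde\chi\in C_c^\infty(\frac32,\frac72)$ equal $1$ on $[2,3]$. For $r\ge R$, set
\[
U=\frac R2\int_R^rj(r')\,\dd r',\qquad V=\frac1R\,\widetilde\chi(r/R)\cos\vartheta .
\]
Both vanish near $r=R$, and $2\,\dd U\wedge\dd V=\dd\theta$. In the layer, the fields $E$, $H$, $B_r$ are supported in $\frac32R\le r\le\frac72R$. Since $U=O(R^{-1})$ and $|\dd\alpha|=O(R^{-3})$, they satisfy
\begin{equation}\label{small}
|E|^2+|H|^2+|B_r|^2=O(R^{-4}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}\,{\bf(i)} and {\bf(ii)}]
Let $\mathcal B=\Sigma\setminus\{r>4R\}$. Conditions {\bf(a)} and {\bf(b)} of Proposition \ref{reduction} hold by construction.

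Condition {\bf(c)} holds on $K$ by Lemma \ref{core}, and on $r_1\le r\le R$ by \eqref{vortical}. On $R<r<4R$, estimates \eqref{shell} and \eqref{small} show that, for large $R$, the static terms of \eqref{matter} together with the electromagnetic terms lie in $\mathcal C$. The vorticity terms lie in the closure of $\mathcal C$. Since $\mathcal C$ is an open convex cone, the sum lies in $\mathcal C$. The same estimates give $|B_r|^2\le\eta\epsilon/2$ there.

For $r\ge\frac72R$ only the static terms remain. They vanish for $r\ge4R$, and the ratio $S/\epsilon=\frac{m}{2(r-2m)}\Pi$ is smooth up to $r=4R$. Proposition \ref{reduction} now gives the solution, with $|B_r|^2\le\eta\epsilon/2\le\eta\rho$. Outside the body $\alpha=0$, so the metric is the static Schwarzschild metric of mass $M_i$.
\end{proof}

\begin{remark}[Sharp surfaces]
The density constructed above tends smoothly to zero at $\partial\mathcal B$. One may instead take $\kappa$ smooth on $(-\infty,4]$ with $\kappa'(4^-)>0$. The solid then has positive density up to its surface. The functions $f$, $N$, $N'$ are continuous at $r=4R$, so the Israel--Darmois conditions hold. The normal stress is zero there, and the electromagnetic field vanishes nearby. All the junction conditions of \cite{GB2025} are thus satisfied.
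\end{remark}

\begin{remark}[Splitting of the stress-energy-momentum tensor]
One might prefer to assign to the field the vacuum Maxwell tensor of $F$, instead of that of $\mathcal H$. This changes the part assigned to the solid by $O\big((|E|+|H|+|B_r|)|B_r|\big)$. By \eqref{leading} and \eqref{small}, the change is $O(\sqrt\eta\,\epsilon)$ when $s$ and $R$ are large. Since $\|S\|<\epsilon/2$, for small $\eta$ both parts satisfy the dominant energy condition with this splitting as well.
\end{remark}

\section{Completeness, causal structure, and mass}\label{global}

\subsection{Global properties of the solutions}

\begin{proof}[Proof of Theorem \ref{main}\,{\bf(iii)} and {\bf(iv)}]
The metric $h$ is complete, $N$ lies between two positive constants, and $\alpha$ has compact support. In particular, $\partial_t$ is timelike. Along a geodesic $(t,x)$, the energy $\mathsf e=N^2(\dot t+\alpha(\dot x))$ and the squared norm $\mathsf n$ of the velocity are constant. Hence $|\dot x|^2=\mathsf n+\mathsf e^2/N^2$ is bounded, and so is $\dot t$. On a finite parameter interval, the velocity therefore stays in a compact subset of $T\mathcal M$, and the geodesic extends. This proves {\bf(iii)}.

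Let $c$ be a regular curve in $\Sigma$ and let $\varkappa>1$. The lift of $c$ defined by $\dot t=\varkappa|\dot c|/N-\alpha(\dot c)$ is timelike and future-directed. Along it, $t$ changes by
\begin{equation}\label{lift}
\Delta t=\varkappa\,\mathsf L(c)-\int_c\alpha .
\end{equation}
Given $x,y\in\Sigma$, choose a regular curve $c$ from $x$ to $y$ which runs $p$ times around $c_0$. By \eqref{loop}, $\mathsf L(c)-\int_c\alpha\to-\infty$ as $p\to\infty$. Any prescribed value of $\Delta t$ is thus attained for large $p$ and a suitable $\varkappa>1$. Taking $c$ to be a smooth closed curve through $x$ and $\Delta t=0$ gives a closed timelike curve. This proves {\bf(iv)}.
\end{proof}

The choices $\overline\Sigma=S^3$ and $k=1,2$ give the statements announced in the introduction.

\begin{corollary}
The system \eqref{EM} has smooth, stationary, geodesically complete solutions, with a compact body obeying the dominant and strong energy conditions, of each of the following kinds:
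\begin{itemize}
\item[\bf(i)] a spacetime on $\R^4$ with closed timelike curves and a Schwarzschild exterior of any positive mass;
\item[\bf(ii)] a spacetime on $\R^4$ of any negative ADM mass;
\item[\bf(iii)] a nonflat spacetime on $\R^4$ which is exactly Minkowski outside the body;
\item[\bf(iv)] a horizonless wormhole on $\R^2\times S^2$, traversable in both directions, whose two ends are Schwarzschild with arbitrary masses.
\end{itemize}
\end{corollary}

\subsection{Necessity of chronology violation}

We finally show that the closed timelike curves in Theorem \ref{main} cannot be removed when the mass is nonpositive or the topology is nontrivial. We use two known theorems.
\begin{itemize}
\item[-] \emph{Positive mass} (\cite{Wi1981}, \cite{PaTa1982}). Suppose a spacetime obeying the dominant energy condition contains a complete oriented spacelike hypersurface, made of a compact set and finitely many asymptotically flat ends. Then each end has nonnegative ADM energy. If one of these energies vanishes, spacetime is flat along the hypersurface.
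\item[-] \emph{Topological censorship} (\cite{FrScWi1993}, \cite{Ga1995}, \cite{GSWW1999}). In a globally hyperbolic spacetime with asymptotically flat ends obeying the null energy condition, no causal curve joins the past null infinity of one end to the future null infinity of another. The domain of outer communication of each end is simply connected.
\end{itemize}
Say that the dominant energy condition is \emph{strict} at a point if $Ein(v,w)>0$ for all nonzero future causal vectors $v,w$ there. This holds inside the bodies of Theorem \ref{main}, and in particular over $\supp\alpha$.

\begin{proposition}\label{sharp}
Let $\Sigma$ be as in Theorem \ref{main}. Let $\mathsf g$ be a smooth metric of the form \eqref{metric}, with Schwarzschild ends and with $\supp\alpha$ compact and nonempty. Assume that the dominant energy condition holds everywhere and is strict over $\supp\alpha$. If $\mathsf g$ has no closed timelike curve, then $\Sigma$ is diffeomorphic to $\R^3$ and its mass is positive.
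\end{proposition}

\begin{proof}
By \eqref{lift}, we have $\int_c\alpha\le\mathsf L(c)$ for every closed curve. Fix $x_0\in\Sigma$ and let $w(x)$ be the infimum of $\mathsf L(c)-\int_c\alpha$ over curves from $x_0$ to $x$. This function is finite and locally Lipschitz, and $N|\dd w+\alpha|\le1$ almost everywhere.

Let $d$ be the optical distance to a compact neighborhood of $\supp\alpha$, and let $C$ exceed $|w|$ on this neighborhood. Truncate $w$ between $-(C-d)_+$ and $(C-d)_+$. This preserves the gradient bound and makes $w$ compactly supported. For $0<\sigma<1$, mollifying $\sigma w$ gives a smooth compactly supported function $w_\sigma$ with
\[
\sup_\Sigma N|\dd w_\sigma+\sigma\alpha|<1 .
\]

Consider $\mathsf g_\sigma=-N^2(\dd t+\sigma\alpha)^2+h$. It agrees with $\mathsf g$ away from $\supp\alpha$. By strictness and compactness, it satisfies the dominant energy condition for $\sigma$ close to $1$, strictly over $\supp\alpha$. The graph $t=w_\sigma$ is spacelike and complete for $\mathsf g_\sigma$, and is a static slice far out. Along future causal curves, the increase of $t-w_\sigma$ is at least a fixed multiple of the optical length. So the graph is a Cauchy surface.

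Since $\mathsf g_\sigma$ is not flat along the graph, all masses are positive. Every curve in $\Sigma$ lifts to a future timelike curve through any point above it, so every event communicates with every end. Topological censorship then gives $k=1$ and $\pi_1(\Sigma)=1$. By the Poincar\'e conjecture, proved by Perelman, $\overline\Sigma=S^3$.
\end{proof}

\section{Conclusion}\label{conclusion}

We have shown that a finite body made of causal matter can support a complete stationary spacetime with closed timelike curves. Once such curves are allowed, the dominant and strong energy conditions restrict neither the mass nor the orientable topology of an isolated system. Within the class of spacetimes considered here, the single assumption of chronology restores both restrictions.

The material description made the construction possible without solving an elliptic system. The reference tensors account for the energy, stress, and charge that the geometry demands, and covariance gives the equilibrium of the solid. Only the Poynting identity and a pointwise inequality remain to be arranged.

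Several questions are left open. Our magnetization is arbitrarily weak but not zero, and it would be interesting to remove it. The method also uses the shear stresses of the solid, so it does not decide whether a finite body of dust or perfect fluid can violate chronology.

\end{document}
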